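\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{Rmk}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Ga}{\Gamma}
\newcommand{\ga}{\gamma}
\newcommand{\F}{\mathcal F}
\newcommand{\E}{\mathcal E}
\newcommand{\br}{\mathbb R}
\newcommand{\ba}{\backslash}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\op}{\operatorname}
\newcommand{\ov}{\overline}

\begin{document}

\title[The Cowling--Steger theorem for normal subgroups]{The Cowling--Steger theorem for normal subgroups of lattices and a rank dichotomy for boundary representations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that a spherical unitary representation of a rank one simple Lie group remains irreducible on a normal subgroup $\Ga$ of a torsion-free uniform lattice $\Ga_0$ exactly when its spherical function is not square summable over $\Ga$. For the quasi-regular representation on the boundary, this means that $\Ga_0/\Ga$ has polynomial growth of degree at most $6$, whereas ergodicity of the geodesic flow requires degree at most $2$. For the analogous subgroups of a product of $r$ rank one groups, the threshold is $6r$.
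\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $G$ be the identity component of the isometry group of a rank one symmetric space $X$ of non-compact type, with curvature at most $-1$. Fix $o\in X$ with stabilizer $K$, and write $|g|=d(o,go)$. Let $\nu$ be the $K$-invariant probability measure on $\partial X$, let $2\rho$ be the volume growth exponent of $X$, and set $b_\xi(x)=\lim_{y\to\xi}\big(d(x,y)-d(o,y)\big)$ for $\xi\in\partial X$. The spherical functions of $G$ are
$$\varphi_z(g)=\int_{\partial X}e^{-(\rho+z)b_\xi(go)}\,d\nu(\xi),\qquad z\in\mathbb C .$$
A non-trivial irreducible unitary representation of $G$ with a $K$-fixed unit vector has some $\varphi_z$ as the diagonal coefficient of that vector. We call it {\it spherical} and denote it by $\pi_z$. One may take either $z\in i\br$ (the principal series) or $z\in(0,\rho)$ (the complementary series) \cite{Ko}. The principal series acts on $L^2(\partial X,\nu)$ by
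$$\pi_z(g)f(\xi)=e^{-(\rho+z)b_\xi(go)}f(g^{-1}\xi),$$
and $\pi_0$ is the quasi-regular representation of the boundary action.

\subsection*{The Cowling--Steger theorem}
For lattices, the behavior of these representations under restriction is classical.

\begin{theorem}[\cite{CS}]\label{cs}
Let $\Ga_0<G$ be a lattice. If an irreducible unitary representation of $G$ is not in the discrete series, then its restriction to $\Ga_0$ is irreducible.
\end{theorem}

This paper concerns what becomes of Theorem \ref{cs} in infinite covolume. For $\pi_0$, the question is an instance of the problem, posed by Bader and Muchnik \cite{BM}, of deciding which non-singular actions have an irreducible quasi-regular representation. As Garncarek points out in \cite{Ga}, it is poorly understood how this property relates to the dynamics of the action.

Irreducibility has been proved for the natural conformal measures on the boundaries of free groups \cite{FP}, fundamental groups of closed negatively curved manifolds \cite{BM}, hyperbolic groups \cite{Ga,Gl}, certain groups acting on CAT$(-1)$ spaces \cite{Bo}, and mapping class groups \cite{Ma}. See \cite{BoM} for Gibbs measures and \cite{BHO} for reducible Poisson boundaries. For the conformal measures just listed, the diagonal action on pairs of boundary points is ergodic.

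By the Hopf--Tsuji--Sullivan dichotomy (\cite{Su}, \cite[Thm. 1.7]{Ro}, \cite[Thm. 1.1]{BLLO}), a non-elementary discrete subgroup $\Ga<G$ acts ergodically on $(\partial X\times\partial X,\nu\otimes\nu)$ if and only if
\begin{equation}\label{div}
\sum_{\ga\in\Ga}e^{-2\rho|\ga|}=\infty .
\end{equation}
Otherwise the action is completely dissipative. One might expect \eqref{div} to govern irreducibility as well. We show that it does not.

\subsection*{The dichotomy for normal subgroups}
For a finitely generated group $Q$, let $D(Q)$ be its degree of polynomial growth, with $D(Q)=\infty$ if the growth is not polynomial. For a normal subgroup $\Ga$ of a uniform lattice $\Ga_0$, condition \eqref{div} is known to be equivalent to $D(\Ga_0/\Ga)\le2$ (see \cite{Re,LS,VSC}). Let $\delta_\Ga$ denote the critical exponent of $\Ga$.

\begin{theorem}\label{main}
Let $\Ga_0<G$ be a torsion-free uniform lattice, $\Ga$ a normal subgroup of $\Ga_0$, and $D=D(\Ga_0/\Ga)$. For every spherical representation $\pi_z$, the following are equivalent:
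\begin{enumerate}
\item $\pi_z|_\Ga$ is irreducible (resp. reducible);
\item $\pi_z|_\Ga$ is disjoint from the regular representation of $\Ga$ (resp. is contained in a multiple of it);
\item $\sum_{\ga\in\Ga}|\varphi_z(\ga)|^2=\infty$ (resp. $<\infty$);
\item one (resp. none) of the following holds:
\begin{enumerate}
\item $z=0$ and $D\le 6$;
\item $z\in i\br-\{0\}$ and $D\le2$;
\item $z\in(0,\rho)$ and $\delta_\Ga>2(\rho-z)$.
\end{enumerate}
\end{enumerate}
\end{theorem}

\begin{Rmk}
\begin{enumerate}
\item The most notable range is $3\le D\le6$. There the geodesic flow of $\Ga\ba X$ is completely dissipative, and $\pi_{i\lambda}|_\Ga$ is reducible for every real $\lambda\neq0$, however small. Nevertheless $\pi_0|_\Ga$ is irreducible.
\item For $7\le D<\infty$, the group $\Ga$ still acts ergodically on $\partial X$ \cite{LS}, but $\pi_0|_\Ga$ is reducible.
\item We do not treat non-spherical representations, non-uniform lattices, or general non-normal subgroups.
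\end{enumerate}
\end{Rmk}

The abelianization of a closed orientable surface group of genus $g$ is $\mathbb Z^{2g}$, so we obtain:

\begin{cor}
Let $\Ga_0<\op{PSL}_2(\br)$ uniformize a closed surface of genus $g\ge2$. The commutator subgroup of $\Ga_0$ acts irreducibly on $L^2(\mathbb S^1)$ if and only if $g\le3$.
\end{cor}

\subsection*{The case of higher rank}
For lattices in simple groups of higher rank, Margulis' normal subgroup theorem leaves nothing to add. Products behave differently. Let $G=G_1\times\cdots\times G_r$, where each $G_i$ is a rank one group as above, with symmetric space $X_i$. The Furstenberg boundary $\F=\prod\partial X_i$ carries the product measure, again denoted by $\nu$. The Harish-Chandra function $\Xi$ is the diagonal coefficient of the constant function $1$ in the quasi-regular representation $L^2(\F,\nu)$.

\begin{theorem}\label{high}
Let $\Ga_0=\Ga_1\times\cdots\times\Ga_r$, where $\Ga_i<G_i$ is a torsion-free uniform lattice. Let $\Ga$ be a normal subgroup of $\Ga_0$ such that every $\Ga_i$ surjects onto $\Ga_0/\Ga$, and set $D=D(\Ga_0/\Ga)$. The following are equivalent:
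\begin{enumerate}
\item $L^2(\F,\nu)$ is an irreducible (resp. reducible) representation of $\Ga$;
\item it is disjoint from the regular representation of $\Ga$ (resp. is contained in a multiple of it);
\item $\sum_{\ga\in\Ga}\Xi(\ga)^2=\infty$ (resp. $<\infty$);
\item $D\le 6\op{rank}G$ (resp. $D>6\op{rank}G$).
\end{enumerate}
Moreover, $\Ga$ acts completely dissipatively on $(\F\times\F,\nu\otimes\nu)$ whenever $D>2\op{rank}G$.
\end{theorem}

\begin{cor}\label{fg}
For every $r\ge2$, the group $\op{PSL}_2(\br)^r$ has a finitely generated discrete subgroup which acts irreducibly on $L^2(\F,\nu)$ and completely dissipatively on $\F\times\F$.
\end{cor}

The strategy comes from the work of Burger, Landesberg, Lee and Oh \cite[Sec. 5 and 6]{BLLO}, which builds on \cite{Su,AS}. They bound a second moment by the square of a partial Poincar\'e series, so that divergence of the series gives recurrence. A polynomial decay rate then decides divergence, which yields their dichotomy at rank $3$ for Anosov groups.

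We carry out the same two steps for the series $\sum\Xi(\ga)^2$. In their second moment, the points $o,\ga o,\ga'o$ lie along a ray. In ours they span a tripod whose center may be far from $\Ga o$, and this is why the estimate survives when geodesics do not recur. The resulting sum resembles the triangle diagram of percolation theory \cite{AN}, which has the same critical dimension.

The second moment controls averages of the operators $\pi_0(\ga)/\Xi(\ga)$, of the kind introduced in \cite{BM} and developed in \cite{Ga,Bo}. We identify their limit by Patterson's construction \cite{Pa}. For the complementary series we use the free semigroups of Bishop and Jones \cite{BJ}. Obtaining subrepresentations from boundary measures of finite energy is in the spirit of \cite{NO}.

\subsection*{Organization}
Section 2 fixes notation and collects heat kernel estimates. Section 3 gives a criterion for irreducibility in terms of an energy. In section 4, we estimate weighted Poincar\'e series and prove Theorem \ref{high}. Section 5 treats the complementary series. In section 6, we treat the rest of the principal series and complete the proof of Theorem \ref{main}.

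\section{Preliminaries}

Throughout, $G$, $\Ga_0$, $\Ga$ and $D$ are as in Theorem \ref{high}, and $Q=\Ga_0/\Ga$. The case $r=1$ is the setting of Theorem \ref{main}. We write $g=(g_1,\dots,g_r)$ and set
$$X=\prod X_i,\qquad \ov X=\prod(X_i\cup\partial X_i).$$
Thus $\ov X$ is compact and contains $\F$. The volume growth exponent of $X_i$ is $2\rho_i$. We write $f\ll f'$ if $f\le Cf'$ for a constant $C$, and $f\asymp f'$ if $f\ll f'\ll f$.

In a rank one factor, $(x|y)_p$ denotes the Gromov product based at $p$, and $(x|y)=(x|y)_o$. It extends continuously to the boundary, and
\begin{equation}\label{gromov}
b_\xi(x)=d(o,x)-2(x|\xi),\qquad (\xi|\eta)_x=(\xi|\eta)+\tfrac12\big(b_\xi(x)+b_\eta(x)\big).
\end{equation}
The shadow $O_\ell(g)$ is the set of $\xi$ for which the ray $[o,\xi)$ meets the ball $B(go,\ell)$. For fixed $\ell$, we have $\nu(O_\ell(g))\ll e^{-2\rho|g|}$.

\subsection*{Matrix coefficients}
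In rank one, we also regard $\varphi_z$ as a function of $t=|g|$. It is positive for real $z$. By Harish-Chandra's expansion \cite[Ch. IV]{He}, there are constants $c_z>0$ such that, as $t\to\infty$,
\begin{equation}\label{asy}
\varphi_0(t)\sim c_0\,te^{-\rho t}\quad\text{and}\quad \varphi_z(t)\sim c_z\,e^{-(\rho-z)t}\quad\text{for }0<z<\rho,
\end{equation}
while
\begin{equation}\label{asy2}
|\varphi_z(t)|\ll e^{-\rho t}\quad\text{for }z\in i\br-\{0\}.
\end{equation}
For a product, $\Xi$ is the product of the functions $\varphi_0$ of the factors.

\begin{lemma}\label{l2}
Let $\pi$ be an infinite dimensional unitary representation of a countable group $\Ga$.
\begin{enumerate}
\item A vector $v$ with $\sum_\ga|\la\pi(\ga)v,v\ra|^2<\infty$ generates a subrepresentation of $\ell^2(\Ga)$. If such vectors span a dense subspace, then $\pi$ is contained in a multiple of $\ell^2(\Ga)$.
\item If $\pi$ is irreducible, then it is disjoint from $\ell^2(\Ga)$.
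\end{enumerate}
\end{lemma}
\begin{proof}
The first assertion of (1) is Godement's theorem \cite[13.8.6]{Di}, and the second follows from it. For (2), suppose that $\pi$ is contained in $\ell^2(\Ga)$, with formal degree $d_\pi>0$, and let $(v_j)$ be an orthonormal basis of its space. By the orthogonality relations, the functions $\ga\mapsto d_\pi^{1/2}\la\pi(\ga)v_j,v_j\ra$ are orthonormal. Bessel's inequality for the Dirac function at the identity gives $d_\pi\dim\pi\le1$, a contradiction.
\end{proof}

\subsection*{Heat kernels}
Let $h_t(s)$ be the heat kernel of a rank one space of dimension $n$, as a function of the distance $s$. By \cite[Thm. 5.9]{ADY}, for $t\ge1$ and $s\ge0$,
\begin{equation}\label{ady}
h_t(s)\asymp t^{-3/2}(1+s)\Big(1+\frac st\Big)^{(n-3)/2}e^{-2\rho s}\,e^{-(s-2\rho t)^2/4t}.
\end{equation}

\begin{lemma}\label{heat}
\begin{enumerate}
\item For all large $T$ and $T\le1+s<2T$,
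$$e^{-2\rho s}\ll\int_{T/4\rho}^{2T/\rho}h_t(s)\,dt .$$
\item For $k\in\{0,2\}$, $R\ge8/\rho$ and $s\ge0$,
$$\int_1^\infty t^ke^{-4\rho t/R}h_t(s)\,dt\ll(1+s)^ke^{-2\rho s-s/R}.$$
\end{enumerate}
\end{lemma}
\begin{proof}
For $|t-s/2\rho|\le\sqrt s$ and $s$ large, \eqref{ady} gives $h_t(s)\asymp s^{-1/2}e^{-2\rho s}$. This proves (1).

For (2), we split the integral into three ranges. If $1\le t\le s/4\rho$, the last factor in \eqref{ady} is at most $e^{-\rho s/4}$, which absorbs both $e^{s/R}$ and all polynomial factors. In the other two ranges we have $e^{-4\rho t/R}\le e^{-s/R}$. If $s/4\rho\le t\le s/\rho$, then $t\asymp s$, and the Gaussian integral shows that $\int t^kh_t(s)\,dt\ll(1+s)^ke^{-2\rho s}$. If $t\ge s/\rho$, the last factor in \eqref{ady} is at most $e^{-\rho^2t/4}$, and $\int t^kh_t(s)\,dt\ll e^{-2\rho s}$.
\end{proof}

We use two known facts about a regular cover $M$ of a closed Riemannian manifold with deck group $Q$. Let $q_t$ be the heat kernel of $M$, and fix $x\in M$.

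\begin{theorem}\label{cover}
\begin{enumerate}
\item \cite{Gr,VSC,PS} If $D=D(Q)<\infty$, then $q_t(x,x)\asymp t^{-D/2}$ for $t\ge1$. If $D=\infty$, then $q_t(x,x)\ll t^{-N}$ for every $N$.
\item \cite{Gr}, \cite[Thm. 1]{LS} If $D<\infty$, then every positive harmonic function on $M$ is constant.
\end{enumerate}
\end{theorem}

When $D=\infty$, upper bounds involving $D$ are understood to hold with $D$ replaced by any finite number. Since $Q$ acts on $M$ by isometries, the semigroup property and the Cauchy--Schwarz inequality give
\begin{equation}\label{offdiag}
q_t(x,gx)\le q_t(x,x)\quad\text{for all }g\in Q.
\end{equation}

\section{A criterion for irreducibility}

In this section, $\pi$ is either the quasi-regular representation on $L^2(\F,\nu)$ or, when $r=1$, a complementary series representation $\pi_z$. Let $e$ be its spherical unit vector and $\varphi$ the corresponding spherical function, which is positive. For $x=go\in X$, put $e_x=\pi(g)e$ and $\varphi(x,y)=\la e_x,e_y\ra$. The vectors $e_x$ span a dense subspace.

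By \eqref{asy}, for each $x\in X$ the function
$$E_x(y)=\frac{\varphi(x,y)}{\varphi(o,y)}$$
extends to a positive continuous function on $\ov X$, with
$$E_x(\xi)=\prod_i e^{-\kappa_ib_{\xi_i}(x_i)}\quad\text{for }\xi\in\F .$$
Here $\kappa_i=\rho_i$ for the quasi-regular representation, and $\kappa_1=\rho-z$ for $\pi_z$. It also follows from \eqref{asy} that moving $x$ and $y$ a bounded distance changes $\varphi(x,y)$ by a bounded factor.

For a probability measure $p$ on $\Ga$, set $\check p(\ga)=p(\ga^{-1})$ and define its {\it energy} by
$$\E(p)=\sum_{\ga,\ga'\in\Ga}p(\ga)p(\ga')\,\frac{\varphi(\ga^{-1}\ga')}{\varphi(\ga)\varphi(\ga')}.$$
Our aim in this section is the following criterion.

\begin{prop}\label{crit}
Suppose that there are probability measures $p_n$ on $\Ga$ and $\sigma_\pm$ on $\F$ such that
\begin{enumerate}
\item $\E(p_n)$ and $\E(\check p_n)$ are bounded;
\item the image of $p_n$ under $\ga\mapsto(\ga^{-1}o,\ga o)$ converges weakly to $\sigma_-\otimes\sigma_+$ on $\ov X\times\ov X$;
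\item $\int E_y\,d\sigma_+\gg\varphi(o,y)$ uniformly for $y\in X$.
\end{enumerate}
Then $\pi|_\Ga$ is irreducible.
\end{prop}

Restricting $p_n$ to a finite set of mass at least $1-1/n$ and renormalizing preserves the hypotheses. We may therefore assume that $p_n$ is finitely supported, and set
$$M_n=\sum_{\ga\in\Ga}p_n(\ga)\frac{\pi(\ga)}{\varphi(\ga)}.$$

\begin{lemma}\label{rankone}
There are vectors $v_\pm$ with $\la v_\pm,e_y\ra=\int E_y\,d\sigma_\pm$ for all $y\in X$. For every $x\in X$,
$$M_ne_x\to\la e_x,v_-\ra v_+\quad\text{and}\quad M_n^*e_x\to\la e_x,v_+\ra v_-\quad\text{weakly}.$$
\end{lemma}
\begin{proof}
For fixed $x$ we have $\varphi(\ga x,\ga'x)\ll\varphi(\ga^{-1}\ga')$. Hence $\|M_ne_x\|^2\ll\E(p_n)$ and $\|M_n^*e_x\|^2\ll\E(\check p_n)$, so both sequences are bounded. Next,
$$\frac{\la\pi(\ga)e_x,e_y\ra}{\varphi(\ga)}=\frac{\varphi(x,\ga^{-1}y)}{\varphi(o,\ga^{-1}y)}\cdot\frac{\varphi(\ga o,y)}{\varphi(\ga o,o)}=E_x(\ga^{-1}y)\,E_y(\ga o).$$
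The difference $E_x(\ga^{-1}y)-E_x(\ga^{-1}o)$ is bounded and tends to $0$ as $\min_i|\ga_i|\to\infty$. Since $\sigma_\pm$ are supported on $\F$, hypothesis (2) gives
$$\la M_ne_x,e_y\ra\to\int E_x\,d\sigma_-\int E_y\,d\sigma_+ .$$
As $E_o=1$, the bounded sequences $M_ne$ and $M_n^*e$ converge weakly to vectors $v_+$ and $v_-$ with the stated coefficients. The remaining limits follow from the same formula.
\end{proof}

\subsection*{Proof of Proposition \ref{crit}}
Let $A$ be a bounded operator commuting with $\pi(\Ga)$. Then $\la M_ne,A^*e_y\ra=\la Ae,M_n^*e_y\ra$ for all $y$. By Lemma \ref{rankone}, in the limit we get
$$\la Av_+,e_y\ra=\la Ae,v_-\ra\la v_+,e_y\ra .$$
So $v_+$, which is non-zero, is an eigenvector of $A$. Consequently every such $A$ acts as a scalar on the closed span $H_+$ of $\pi(\Ga)v_+$. It remains to show that $H_+$ is the whole space.

Let $g\in\Ga_0$. By hypothesis (3),
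$$\la\pi(g)v_+,v_+\ra=\lim_n\sum_\ga p_n(\ga)\frac{\la e_{g\ga o},v_+\ra}{\varphi(\ga)}\gg\inf_\ga\frac{\varphi(g\ga)}{\varphi(\ga)}>0 .$$
Since $\Ga$ is normal in $\Ga_0$, the orthogonal projection onto $\pi(g)H_+$ commutes with $\pi(\Ga)$. It therefore acts on $H_+$ as $0$ or $1$, and the last display excludes $0$. Hence $H_+\subset\pi(g)H_+$ for all $g\in\Ga_0$, so $H_+$ is $\Ga_0$-invariant. By Theorem \ref{cs}, applied to each factor, $\pi|_{\Ga_0}$ is irreducible. Thus $H_+$ is the whole space. \qed

\section{Weighted Poincar\'e series}

For $g\in\Ga_0$, $k\in\{0,2\}$ and $1\le R\le\infty$, set
$$w(g)=\prod_ie^{-2\rho_i|g_i|},\qquad W_{k,R}(g)=w(g)\prod_i(1+|g_i|)^ke^{-|g_i|/R},$$
$$Z_k(R)=\sum_{\ga\in\Ga}W_{k,R}(\ga).$$
Thus $Z_0(\infty)$ is the Poincar\'e series, and $W_{2,\infty}\asymp\Xi^2$ by \eqref{asy}. For $R<\infty$ the sum $Z_k(R)$ is finite, and $p_{k,R}=W_{k,R}/Z_k(R)$ is a symmetric probability measure on $\Ga$. The main result of this section is:

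\begin{prop}\label{six}
If $D\le6r$, then $L^2(\F,\nu)$ is an irreducible representation of $\Ga$.
\end{prop}

We will check the hypotheses of Proposition \ref{crit} for $p_{2,R}$ as $R\to\infty$. Below, $T$ always ranges over $1,2,4,8,\dots$. The {\it height} of $g\in\Ga_0$ is the $T$ for which $T\le1+\max_i|g_i|<2T$.

\subsection*{Counting in cosets}
For a coset $q\in Q$, let $m_T(q)$ be the sum of $w(g)$ over all $g\in q$ of height $T$.

\begin{lemma}\label{count}
We have
$$\sum_{q\in Q}m_T(q)\ll T^r\quad\text{and}\quad\sup_{q\in Q}m_T(q)\ll T^{r-D/2}.$$
For fixed $B>0$, the elements with $\min_i|g_i|\le B$ contribute $\ll T^{r-1-D/2}$ to $m_T(q)$.
\end{lemma}
\begin{proof}
By volume comparison, $\Ga_i$ has $\ll e^{2\rho_is}$ elements with $|g_i|\le s$. Hence
\begin{equation}\label{onefactor}
\sum_{g_i\in\Ga_i,\ |g_i|<2T}e^{-2\rho_i|g_i|}\ll T,
\end{equation}
which gives the first bound.

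For the other bounds we may assume that $T$ is large. An element $g\in q$ of height $T$ has a coordinate $j$ with $T\le1+|g_j|<2T$. Fix $j$ and the other coordinates of $g$. Then $g_j$ ranges within a single coset of $N_j=\Ga\cap\Ga_j$. By hypothesis, the cover $N_j\ba X_j\to\Ga_j\ba X_j$ has deck group $Q$; let $q^j_t$ be its heat kernel. Lemma \ref{heat}(1), \eqref{offdiag} and Theorem \ref{cover}(1) give
$$\sum_{g_j}e^{-2\rho_j|g_j|}\ll\int_{T/4\rho_j}^{2T/\rho_j}q^j_t(o,o)\,dt\ll T^{1-D/2}.$$
Each of the other $r-1$ coordinates contributes a factor $\ll T$ by \eqref{onefactor}. A coordinate with $|g_i|\le B$ is different from $j$ for large $T$, and it contributes only a bounded factor.
\end{proof}

\begin{lemma}\label{first}
Let $k\in\{0,2\}$ and $\alpha=(k+1)r-D/2$.
\begin{enumerate}
\item If $\alpha<0$, then $Z_k(\infty)<\infty$.
\item If $\alpha\ge0$, then for all large $R$,
$$Z_k(R)\asymp\sum_{T\le R}T^\alpha\asymp\sum_TT^\alpha e^{-T/R}.$$
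In particular $Z_k(\infty)=\infty$. Moreover, for every $B>0$,
$$\lim_{R\to\infty}p_{k,R}\{\ga:\min_i|\ga_i|\le B\}=0 .$$
\end{enumerate}
\end{lemma}
\begin{proof}
By Lemma \ref{count}, $Z_k(R)\ll\sum_TT^{\alpha}e^{-T/R}$. This proves (1) and the upper bound in (2).

For the lower bound, let $h^i_t$ be the heat kernel of $X_i$. For $\mathbf t=(t_1,\dots,t_r)$, set
$$q_{\mathbf t}(x,y)=\sum_{\ga\in\Ga}\prod_ih^i_{t_i}\big(d(x_i,\ga_iy_i)\big).$$
This is the kernel of a product of $r$ commuting self-adjoint contraction semigroups on $L^2(\Ga\ba X)$. Therefore $q_{\mathbf t}(o,o)=\|q_{\mathbf t/2}(o,\cdot)\|_2^2$ is non-increasing in each $t_i$. When all the $t_i$ are equal, $q_{\mathbf t}$ is the heat kernel of $\Ga\ba X$. So Theorem \ref{cover}(1) gives $q_{\mathbf t}(o,o)\gg T^{-D/2}$ for $\mathbf t\in[T,2T)^r$. Applying Lemma \ref{heat}(2) in each factor, we get
$$Z_k(R)\gg\int_{[1,\infty)^r}q_{\mathbf t}(o,o)\prod_it_i^ke^{-4\rho_it_i/R}\,d\mathbf t\gg\sum_{T\le R}T^{kr+r-D/2}.$$

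Finally, by Lemma \ref{count}, the elements with $\min_i|\ga_i|\le B$ contribute $\ll\sum_TT^{\alpha-1}e^{-T/R}$ to $Z_k(R)$, and this is $o(Z_k(R))$.
\end{proof}

\subsection*{The second moment}
The next estimate is the key step. The energy is taken with respect to $\varphi=\Xi$.

\begin{lemma}\label{second}
If $D\le6r$, then $\E(p_{2,R})$ is bounded as $R\to\infty$.
\end{lemma}
\begin{proof}
Write $\|g\|=\sum_i|g_i|$. Since $W_{2,\infty}\asymp\Xi^2$, we need to show that
\begin{equation}\label{triangle}
\sum_{\ga,\ga'\in\Ga}\Xi(\ga)\,\Xi(\ga')\,\Xi(\ga^{-1}\ga')\,e^{-(\|\ga\|+\|\ga'\|)/R}\ll Z_2(R)^2 .
\end{equation}
Fix $\ga,\ga'\in\Ga$. As $X_i$ is hyperbolic and $\Ga_i$ is cocompact, there is $g_i\in\Ga_i$ such that $g_io$ lies within a uniform distance of all three sides of the triangle with vertices $o,\ga_io,\ga_i'o$. Set
$$a=g^{-1},\qquad b=g^{-1}\ga,\qquad c=g^{-1}\ga'.$$
These three elements lie in the same coset of $\Ga$, and they determine $(\ga,\ga')=(a^{-1}b,a^{-1}c)$. Up to a uniformly bounded additive error,
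$$|\ga_i|=|a_i|+|b_i|,\qquad|\ga_i'|=|a_i|+|c_i|,\qquad|\ga_i^{-1}\ga_i'|=|b_i|+|c_i| .$$
Let $T_1\le T_2\le T_3$ be the heights of $a,b,c$ in increasing order. In each factor, one of these three lengths is $\ll T_2$ and the other two are $\ll T_3$. By \eqref{asy}, the term of \eqref{triangle} indexed by $(\ga,\ga')$ is therefore
$$\ll(T_2T_3^2)^r\,w(a)w(b)w(c)\,e^{-(T_2+T_3)/R}.$$
By Lemma \ref{count}, the sum of $w(a)w(b)w(c)$ over all triples with these heights and lying in a common coset is
$$\ll\sum_{q\in Q}m_{T_1}(q)m_{T_2}(q)m_{T_3}(q)\ll T_1^r\,(T_2T_3)^{r-D/2}.$$
Since $\sum_{T_1\le T_2}T_1^r\ll T_2^r$, the left hand side of \eqref{triangle} is
$$\ll\sum_{T_2,T_3}(T_2T_3)^{3r-D/2}e^{-(T_2+T_3)/R}=\Big(\sum_TT^{3r-D/2}e^{-T/R}\Big)^2 .$$
This is $\ll Z_2(R)^2$ by Lemma \ref{first}(2).
\end{proof}

\subsection*{Equidistribution}

\begin{lemma}\label{equi}
Let $k\in\{0,2\}$ and $D\le2(k+1)r$. As $R\to\infty$, the image of $p_{k,R}$ under $\ga\mapsto(\ga^{-1}o,\ga o)$ converges weakly to $\nu\otimes\nu$.
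\end{lemma}
\begin{proof}
Let $\sigma$ be a limit along a subsequence. By Lemma \ref{first}(2), it is supported on $\F\times\F$. Fix a non-negative $\psi\in C(\ov X)$ and define a measure $m$ on $\F$ by
$$\int\chi\,dm=\int\psi(\xi)\chi(\eta)\,d\sigma(\xi,\eta).$$
Put $P(x,\eta)=\prod_ie^{-2\rho_ib_{\eta_i}(x_i)}$, and fix $g\in\Ga$. The ratio $W_{k,R}(g^{-1}\ga)/W_{k,R}(\ga)$ is bounded, and it tends to $P(go,\eta)$ when $R\to\infty$ and $\ga o\to\eta\in\F$. Hence, for $\chi\in C(\ov X)$,
\begin{align*}
\int\chi(g^{-1}\eta)P(go,\eta)\,dm(\eta)&=\lim\sum_\ga p_{k,R}(g^{-1}\ga)\,\psi(\ga^{-1}o)\,\chi(g^{-1}\ga o)\\
&=\lim\sum_\ga p_{k,R}(\ga)\,\psi(\ga^{-1}g^{-1}o)\,\chi(\ga o)=\int\chi\,dm .
\end{align*}
In the last step we used that $\ga^{-1}g^{-1}o$ stays at a bounded distance from $\ga^{-1}o$. Thus
\begin{equation}\label{conf}
g_*m=P(go,\cdot)\,m\quad\text{for all }g\in\Ga .
\end{equation}
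It follows that the non-negative harmonic function $x\mapsto\int P(x,\eta)\,dm(\eta)$ is $\Ga$-invariant. By Theorem \ref{cover}(2), it is constant. A measure on $\F$ is determined by its Poisson integral, so $m$ is a multiple of $\nu$. Since $\psi$ is arbitrary, $\sigma=\sigma'\otimes\nu$ for some probability measure $\sigma'$. The symmetry of $p_{k,R}$ gives $\sigma'=\nu$.
\end{proof}

\subsection*{Proof of Proposition \ref{six}}
The measures $p_{2,R}$ are symmetric, so Lemmas \ref{second} and \ref{equi} give hypotheses (1) and (2) of Proposition \ref{crit}, with $\sigma_\pm=\nu$. Hypothesis (3) holds because $\int E_{go}\,d\nu=\Xi(g)$. \qed

\subsection*{Proof of Theorem \ref{high}}
If $D\le6r$, the representation is irreducible by Proposition \ref{six}, and the first cases of (2) and (3) follow from Lemma \ref{l2}. If $D>6r$, then $\Xi\in\ell^2(\Ga)$ by Lemma \ref{first}(1). Every vector $e_x$ then has a square summable diagonal coefficient, and Lemma \ref{l2} gives the second cases of (1) and (2).

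Now let $D>2r$, and let $\Omega\subset\F\times\F$ be a compact set of pairs $(\xi,\eta)$ with $\xi_i\neq\eta_i$ for all $i$. If $(\xi,\eta)\in\Omega\cap\ga\Omega$, then for each $i$ the geodesic from $\xi_i$ to $\eta_i$ passes within a bounded distance of both $o$ and $\ga_io$. So $\xi_i$ or $\eta_i$ lies in $O_\ell(\ga_i)$, where $\ell$ depends only on $\Omega$. Hence $(\nu\otimes\nu)(\Omega\cap\ga\Omega)\ll w(\ga)$, which is summable by Lemma \ref{first}(1). By the Borel--Cantelli lemma, almost every point of $\Omega$ returns to $\Omega$ only finitely often. Countably many such sets cover a conull set, so the action is completely dissipative. \qed

\subsection*{Proof of Corollary \ref{fg}}
Choose $d$ with $2r<d\le6r$, closed surface groups $\Ga_i$ of genus at least $d/2$, and surjections $\theta_i:\Ga_i\to\mathbb Z^d$. Theorem \ref{high} applies to the kernel $\Ga$ of $\theta_1+\cdots+\theta_r$. The group $\Ga$ projects onto the finitely generated group $\Ga_2\times\cdots\times\Ga_r$ with kernel $\ker\theta_1$, which is the normal closure in $\Ga_1$ of a finite set. As $\Ga$ also projects onto $\Ga_1$, this kernel is the normal closure of the same set in $\Ga$. So $\Ga$ is finitely generated. \qed

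\section{Dichotomy for the complementary series}

From now on $r=1$. In this section, $\pi_z$ belongs to the complementary series and $\kappa=\rho-z$, so that $\varphi_z(g)\asymp e^{-\kappa|g|}$. The energy then takes the form
\begin{equation}\label{energy}
\E(p)\asymp\sum_{\ga,\ga'}p(\ga)p(\ga')\,e^{2\kappa(\ga o|\ga'o)} .
\end{equation}

\begin{prop}\label{comp}
If $\delta_\Ga>2\kappa$, then $\pi_z|_\Ga$ is irreducible. If $\delta_\Ga\le2\kappa$, then $\sum_{\ga\in\Ga}e^{-2\kappa|\ga|}<\infty$.
\end{prop}

Recall that a non-trivial normal subgroup of $\Ga_0$ is non-elementary. The following lemma is a two-sided form of the construction in \cite{BJ}.

\begin{lemma}\label{tree}
Suppose that $\delta_\Ga>2\kappa$. There are constants $C_1>0$ and $L>2C_1$, and a finite set $S\subset\Ga$ with $\#S>e^{2\kappa(L+1)}$, such that the following hold for words in $S$, and also for words in $S^{-1}$:
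\begin{enumerate}
\item $(g_1\cdots g_jo\,|\,g_1\cdots g_no)\ge j(L-2C_1)-C_1$ for $0\le j\le n$;
\item if two words $\ga,\ga'$ of length $n$ have a longest common prefix of $j$ letters, then $(\ga o|\ga'o)\le(j+1)(L+1)$.
\end{enumerate}
\end{lemma}
\begin{proof}
Fix $2\kappa<s'<s<\delta_\Ga$, and call a subset of $\Ga$ {\it large} if the sum of $e^{-s|\ga|}$ over it diverges. By compactness, there is $(\xi,\eta)\in\partial X\times\partial X$ such that $\{\ga:(\ga^{-1}o,\ga o)\in U\}$ is large for every neighborhood $U$ of $(\xi,\eta)$. Right multiplication by $g\in\Ga$ shows that $(g^{-1}\xi,\eta)$ has the same property. Since $\Ga$ is non-elementary, we may assume that $\xi\ne\eta$. We obtain a large set $\Ga'$ and a constant $C_0$ such that $(g^{-1}o|g'o)\le C_0$ for all $g,g'\in\Ga'$.

Let $\delta_0$ be a hyperbolicity constant of $X$. By the local-to-global property of hyperbolic spaces, there is $C_1$, depending only on $C_0$ and $\delta_0$, such that
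\begin{equation}\label{chain}
(o\,|\,g_1\cdots g_no)_{g_1\cdots g_jo}\le C_1\qquad(0\le j\le n)
\end{equation}
whenever the letters all lie in $\Ga'$, or all lie in $\Ga'^{-1}$, and all the $|g_i|$ are sufficiently large.

As $\Ga'$ is large, there are arbitrarily large integers $L$ for which $\Ga'$ has at least $e^{s'L}$ elements with $L\le|g|<L+1$. Let $\Delta=2(C_1+2\delta_0+2)$. By discreteness, a fixed positive proportion of these elements form a set $S$ such that $d(go,g'o)\ge\Delta$ and $d(g^{-1}o,g'^{-1}o)\ge\Delta$ for all distinct $g,g'\in S$. For large $L$ we have $\#S>e^{2\kappa(L+1)}$.

By \eqref{chain} and induction, $|g_1\cdots g_j|\ge j(L-2C_1)$. Another application of \eqref{chain} gives (1).

Statement (2) is clear if $j=n$. Otherwise write $\ga=vgu$ and $\ga'=vg'u'$, where $v$ is the common prefix and $g\neq g'$ are letters. By \eqref{chain}, both $(go|guo)$ and $(g'o|g'u'o)$ are at least $L-C_1$. If $(guo|g'u'o)\ge L$, then hyperbolicity gives $(go|g'o)\ge L-C_1-2\delta_0$. This contradicts $(go|g'o)\le L+1-\Delta/2$. Hence
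$$(\ga o|\ga'o)\le|v|+(guo|g'u'o)\le j(L+1)+L .\qedhere$$
\end{proof}

\subsection*{Proof of Proposition \ref{comp}}
Suppose that $\delta_\Ga>2\kappa$. Let $p_n$ be the law of $g_1\cdots g_n$, where the $g_i$ are independent and uniformly distributed on $S$. Two independent words share their first $j$ letters with probability $(\#S)^{-j}$. By \eqref{energy} and Lemma \ref{tree}(2),
$$\E(p_n)+\E(\check p_n)\ll\sum_{j\ge0}(\#S)^{-j}e^{2\kappa(j+1)(L+1)}<\infty .$$

By Lemma \ref{tree}(1), the points $g_1\cdots g_no$ converge to a random point of $\partial X$; let $\sigma_+$ be its law. Define $\sigma_-$ in the same way using $S^{-1}$. The same lemma shows that, up to an error in $\ov X$ tending uniformly to zero, $\ga o$ is determined by the first half of the word $\ga=g_1\cdots g_n$ and $\ga^{-1}o$ by the second half. The two halves are independent, so the law of $(\ga^{-1}o,\ga o)$ converges to $\sigma_-\otimes\sigma_+$. Finally, for every $\eta\in\partial X$,
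$$E_y(\eta)\ge e^{-\kappa d(o,y)}\gg\varphi_z(o,y).$$
Proposition \ref{crit} now shows that $\pi_z|_\Ga$ is irreducible.

The second assertion is clear if $\delta_\Ga<2\kappa$. Suppose that $\delta_\Ga=2\kappa$. By \cite{MYJ}, if a non-elementary normal subgroup of a discrete isometry group of a proper hyperbolic space is of divergence type, then the two groups have the same critical exponent. Since $\delta_\Ga<2\rho=\delta_{\Ga_0}$, the Poincar\'e series of $\Ga$ converges at $\delta_\Ga$. \qed

\section{Dichotomy for the principal series}

It remains to consider $z=i\lambda$ with $\lambda\in\br-\{0\}$. The spherical function now oscillates, so Proposition \ref{crit} does not apply. We use vectors that vanish on open sets instead, for which the second moment reduces to the classical one.

\begin{prop}\label{princ}
If $D\le2$, then $\pi_{i\lambda}|_\Ga$ is irreducible.
\end{prop}

Assume that $D\le2$, and write $\pi=\pi_{i\lambda}$ and
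$$p_R(\ga)=p_{0,R}(\ga)=e^{-(2\rho+1/R)|\ga|}/Z_0(R).$$
By Lemma \ref{first}(2), condition \eqref{div} holds. Hence $\Ga$ acts ergodically on $\partial X\times\partial X$, and therefore on $\partial X$.

\begin{lemma}\label{phase}
As $R\to\infty$, the complex measures $\sum_\ga p_R(\ga)e^{-2i\lambda|\ga|}\delta_{(\ga^{-1}o,\ga o)}$ converge weakly to $0$.
\end{lemma}
\begin{proof}
Let $\sigma$ be a limit along a subsequence. By Lemma \ref{equi}, $|\sigma|\le\nu\otimes\nu$. Given $\psi\in C(\ov X)$, define $m$ from $\sigma$ as in the proof of that lemma. Then $m=F\nu$ for a bounded function $F$, and it suffices to show that $F=0$.

The change of variables which led to \eqref{conf} now gives
$$g_*m=e^{-(2\rho+2i\lambda)b_\eta(go)}m\qquad(g\in\Ga),$$
that is, $F(g^{-1}\eta)=e^{-2i\lambda b_\eta(go)}F(\eta)$ almost everywhere. By \eqref{gromov}, the function
$$F(\xi)F(\eta)\,e^{4i\lambda(\xi|\eta)}$$
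is $\Ga$-invariant, so it is almost everywhere equal to a constant $c$.

Suppose that $c\ne0$. Fixing two generic values of $\eta$, we see that $F$ agrees almost everywhere with a continuous function. For this version of $F$ the identity holds for all $\xi\neq\eta$. Hence $F$ does not vanish, and $e^{4i\lambda(\xi|\eta)}$ has a limit as $\xi\to\eta$. This is impossible, since $(\xi|\eta)$ tends continuously to infinity along a path. So $c=0$, and $F=0$.
\end{proof}

The next estimate is the classical second moment bound (\cite{Su,AS}, \cite[Sec. 5]{BLLO}).

\begin{lemma}\label{shadow}
For each $\ell>0$, the functions $\sum_\ga p_R(\ga)e^{2\rho|\ga|}\mathbf 1_{O_\ell(\ga)}$ are bounded in $L^2(\nu)$, uniformly in $R$.
\end{lemma}
\begin{proof}
If $|\ga|\le|\ga'|$ and $O_\ell(\ga)$ meets $O_\ell(\ga')$, then $|\ga'|\ge|\ga|+|\ga^{-1}\ga'|-4\ell$. Such a pair contributes to the square of the norm at most a constant times
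$$Z_0(R)^{-2}e^{-(2\rho+1/R)|\ga'|}\ll p_R(\ga)\,p_R(\ga^{-1}\ga').$$
The right hand side sums to at most $1$.
\end{proof}

\subsection*{Proof of Proposition \ref{princ}}
Let $A$ be a bounded operator commuting with $\pi(\Ga)$. Fix $f_1,f_2\in C(\partial X)$ and a function $\Phi\in C(\ov X\times\ov X)$ whose support is contained in $(\ov X-\op{supp}f_1)\times(\ov X-\op{supp}f_2)$. Put
$$c_R(\ga)=p_R(\ga)\,\Phi(\ga^{-1}o,\ga o)\,e^{(\rho-i\lambda)|\ga|},$$
$$u_R=\sum_\ga c_R(\ga)\,\pi(\ga)f_1,\qquad v_R=\sum_\ga\ov{c_R(\ga)}\,\pi(\ga^{-1})f_2 .$$
If $c_R(\ga)\ne0$, then $(\zeta|\ga^{-1}o)$ is uniformly bounded for $\zeta\in\op{supp}f_1$. Therefore $\ga\op{supp}f_1\subset O_\ell(\ga)$ for a fixed $\ell$, and
$$|\pi(\ga)f_1|\ll e^{\rho|\ga|}\mathbf 1_{O_\ell(\ga)}.$$
Similarly, $|\pi(\ga^{-1})f_2|\ll e^{\rho|\ga|}\mathbf 1_{O_\ell(\ga^{-1})}$. By Lemma \ref{shadow}, both series converge in $L^2(\nu)$, and $u_R,v_R$ are bounded uniformly in $R$. Since $A$ commutes with $\pi(\Ga)$,
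\begin{equation}\label{commute}
\la u_R,A^*f_2\ra=\la Af_1,v_R\ra .
\end{equation}

We compute the weak limits of $u_R$ and $v_R$. For $\xi\notin\op{supp}f_1$ and $\eta\notin\op{supp}f_2$, set
$$f_1^\sharp(\xi)=\int f_1(\zeta)e^{2(\rho-i\lambda)(\zeta|\xi)}d\nu(\zeta),\qquad f_2^\flat(\eta)=\int\ov{f_2(\zeta)}\,e^{2(\rho+i\lambda)(\zeta|\eta)}d\nu(\zeta).$$
Suppose that $(\ga^{-1}o,\ga o)\to(\xi,\eta)$. Then $\ga\zeta\to\eta$ uniformly on $\op{supp}f_1$, and $\ga^{-1}\zeta\to\xi$ uniformly on $\op{supp}f_2$. Using \eqref{gromov}, we get for every $f\in C(\partial X)$,
\begin{align*}
e^{(\rho-i\lambda)|\ga|}\la\pi(\ga)f_1,f\ra&=\int f_1(\zeta)\,e^{2(\rho-i\lambda)(\zeta|\ga^{-1}o)}\,\ov{f(\ga\zeta)}\,d\nu(\zeta)\to f_1^\sharp(\xi)\ov{f(\eta)},\\
e^{(\rho+i\lambda)|\ga|}\la\pi(\ga)f,f_2\ra&=\int f(\ga^{-1}\zeta)\,e^{2(\rho+i\lambda)(\zeta|\ga o)}\,\ov{f_2(\zeta)}\,d\nu(\zeta)\to f(\xi)f_2^\flat(\eta).
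\end{align*}
The first limit and Lemma \ref{equi} give
\begin{equation}\label{ulim}
\lim_{R\to\infty}\la u_R,f\ra=\iint\Phi(\xi,\eta)f_1^\sharp(\xi)\ov{f(\eta)}\,d\nu(\xi)\,d\nu(\eta).
\end{equation}
In $\la f,v_R\ra$, the second limit appears with the extra factor $e^{-2i\lambda|\ga|}$, so $\la f,v_R\ra\to0$ by Lemma \ref{phase}. As $u_R$ and $v_R$ are bounded, both conclusions extend to all $f\in L^2(\nu)$.

By \eqref{commute}, the integral in \eqref{ulim} vanishes for $f=A^*f_2$. Since $\Phi$ is arbitrary,
$$f_1^\sharp(\xi)\,\ov{A^*f_2(\eta)}=0\quad\text{for a.e. }\xi\notin\op{supp}f_1,\ \eta\notin\op{supp}f_2 .$$
Choose a non-zero $f_1\ge0$ supported in a sufficiently small ball. Then $f_1^\sharp$ is non-zero on an open set, and so $A^*f_2$ vanishes almost everywhere outside $\op{supp}f_2$.

By approximation, $A^*$ preserves $L^2(B)$ for every closed set $B\subset\partial X$, and hence for every Borel set $B$. Thus $A^*$ commutes with $L^\infty(\nu)$ and is the operator of multiplication by a bounded function. This function is $\Ga$-invariant, hence constant by ergodicity. So $A$ is a scalar. \qed

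\subsection*{Proof of Theorem \ref{main}}
The case $z=0$ is Theorem \ref{high} with $r=1$, so let $z\ne0$. If (4b) or (4c) holds, then $\pi_z|_\Ga$ is irreducible by Proposition \ref{princ} or Proposition \ref{comp}. The first cases of (2) and (3) then follow from Lemma \ref{l2}.

Suppose that neither holds, and put $\kappa=\rho-\op{Re}z$. Then $\sum_{\ga\in\Ga}e^{-2\kappa|\ga|}<\infty$, by Lemma \ref{first}(1) for imaginary $z$ and by Proposition \ref{comp} for real $z$. By \eqref{asy} and \eqref{asy2}, every $G$-translate of the spherical vector has a square summable diagonal coefficient on $\Ga$. This gives the second case of (3). These translates span a dense subspace, so Lemma \ref{l2} gives the second cases of (1) and (2). \qed

\end{document}
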